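\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\Car}{\mathcal{C}}
\newcommand{\pp}{\mathfrak{p}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\dlog}{dlog}
\begin{document}

\title{Sublinear bounds for the Mordell--Weil rank\\ of elliptic surfaces over $\PP^1$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Shioda's inequality bounds the rank of an elliptic curve over $\C(t)$ of discriminant degree $12n$ by $10n-2$. We show that the rank is $o(n)$ for all curves with nonconstant $j$-invariant that have a minimal equation with integer coefficients of size at most $\exp(n^{o(1)})$. For coefficients of size polynomial in $n$, the rank over $\C(t)$ is $O(n\exp(-c\sqrt{\log n}))$. The bounds hold uniformly over number fields of small root discriminant. They establish Silverman's conjectured rank bound for curves with small coefficients, and they do so for the geometric rank. Under a good-reduction hypothesis at a single unramified prime $p\geq5$, the rank is at most $11\,n^{1-1/(43\log p)}$, whatever the size of the coefficients.
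\end{abstract}

\section*{1. Introduction.}

\textbf{1.1 Statement of results.}
Let $E$ be an elliptic curve over $\C(t)$ with nonconstant $j$-invariant, given by
\begin{equation}\label{eq:E}
y^2=x^3+a(t)x+b(t),\qquad a,b\in\C[t].
\end{equation}
We always take the equation to be minimal: at no $t\in\C$ do $a$ and $b$ vanish to orders at least $4$ and $6$. Let $n$ be the least integer with $\deg a\leq4n$ and $\deg b\leq6n$, so that the discriminant degree is $12n$. Put
\[
\Delta=4a^3+27b^2,\qquad \theta=2ab'-3a'b.
\]
When counting zeros on $\PP^1$ we regard these as binary forms of degrees $12n$ and $10n-2$. Let $N$ be the conductor degree and $r$ the rank of $E(\C(t))$. Shioda's inequality \cite[Cor.~2.7]{Shioda} says that
\begin{equation}\label{eq:Shioda}
r\leq N-2n-2\leq10n-2.
\end{equation}
This is one of the global constraints in Elkies's study of points of low height \cite{Elkies}, and it is the standard general bound on $r$. The known examples fall far short of it: the current record is $76$ \cite{rank76}, and it is not known whether $r$ is bounded. We prove that the order of magnitude in (\ref{eq:Shioda}) is wrong whenever the coefficients are arithmetically small.

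\begin{theorem}\label{thm:global}
There are absolute constants $c_1,c_2>0$ with the following property. Suppose that $n\geq2$, and that the coefficients of $a$ and $b$ are algebraic integers in a number field of root discriminant $\delta$, with all their conjugates at most $B$ in absolute value. Then
\[
r\leq c_1\,n\,\exp\left(-\frac{c_2\log n}{\sqrt{\log n}+\log\log(3B\delta)}\right).
\]
In particular $r=o(n)$ if $\log(3B\delta)=n^{o(1)}$, and $r\leq c_1n\exp(-\frac12c_2\sqrt{\log n})$ if $\log\log(3B\delta)\leq\sqrt{\log n}$.
\end{theorem}

Nothing is assumed here about the singular fibers, the primes of bad reduction, or the heights of the points. If the reduction at one prime is good enough, we can drop the bound on the coefficients and save a power of $n$. Let $W$ be the ring of Witt vectors of $\overline{\F}_p$, embedded in $\C$.

\begin{theorem}\label{thm:good}
Let $p\geq5$, $n\geq2$ and $a,b\in W[t]$. Suppose that modulo $p$ the form $\Delta$ has $12n$ distinct zeros, and that $\theta$ has no zero of multiplicity $p$ or more. Let $l$ be the largest integer with $p^l<n$. Then
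\[
r\leq(10n-2)\,(42/43)^l\leq 11\,n^{1-1/(43\log p)}.
\]
\end{theorem}

Over a finite field $\F_q$, Brumer \cite{Brumer} bounded the rank over $\F_q(t)$ by $O(N\log q/\log N)$. Silverman \cite[Conj.~4]{Silverman} conjectured an analogue for number fields, which for a fixed number field $F$ predicts that $E(F(t))$ has rank $O(N/\log N)$; see also \cite[Remark~1.13]{GL}. By (\ref{eq:Shioda}) we have $2n\leq N\leq12n$. So Theorem~\ref{thm:global} gives the conjectured bound, for the larger group $E(\C(t))$, whenever $\log\log(3B\delta)$ is at most a small constant times $\log n/\log\log n$.

The earlier improvements of (\ref{eq:Shioda}) known to us are of two kinds. Brumer's bound, applied after reduction, and the descent bounds of Gillibert and Levin \cite{GL} use the Galois action on the constants, and they give no saving over $\C(t)$. The bounds of Stiller \cite{Stiller} and Fastenberg \cite{Fastenberg} do concern $\C(t)$, but require a large cyclic symmetry group. Our theorems cannot follow from the reduced curve alone, because over $\overline{\F}_p(t)$ the rank can grow linearly with $n$ \cite{Ulmer}. We use in an essential way that the points lift modulo $p^2$.

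\medskip
\textbf{1.2 Outline of this paper.}
Both theorems come from a single inequality at a prime $p$, Proposition~\ref{prop:main}. Its proof has four parts.
\begin{itemize}
\item A subgroup of $E(\C(t))$ yields line bundles $L_1,\ldots,L_\rho$ on the Weierstrass model over $W$. The loss $r-\rho$ is at most the drop in the conductor degree modulo $p$.
\item The Chern classes $[L_i]$ modulo $p$ are linearly independent. A relation $\sum m_i[L_i]=0$ whose coefficients are polynomials of degree less than $n/p$ implies the relation $\sum m_i^p[L_i]=0$.
\item The Manin map attaches to $L_i$ a polynomial $\mu_i$ of degree less than $21n$. For coefficients that are $p$-th powers, the $\mu_i$ satisfy nearly the same relations as the $[L_i]$.
\item Multiplying a space of polynomials of degree $O(n)$ by a power of $t$ of degree comparable to $n$ enlarges its span by a fixed factor. Frobenius turns multipliers of small degree into such powers. We therefore gain this factor once for each power of $p$ below $n$, while the dimension stays below $10n$.
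\end{itemize}
Section~2 supplies the first three parts. Section~3 carries out the fourth, and then finds a suitable prime by averaging.

The cocycle computation behind the second part is that of Deligne and Illusie \cite{DI}. We write it with the logarithmic Fermat quotient familiar from Buium's work \cite{Buium}, in a form that survives on a singular surface. Dwork and Ogus \cite{DO} used lifting modulo $p^2$ in a related way, to constrain Jacobians. The Manin map is from \cite{Manin}; for characteristic $p$ see \cite{Voloch}.

\medskip
\textbf{1.3 What remains open.}
We do not prove that ranks over $\C(t)$ or $\Q(t)$ are bounded. Nor do we prove Silverman's conjecture for arbitrary coefficients. Once $\log B$ is as large as $n$, most singular fibers may collide modulo every prime below $n$, and then our argument gives nothing. Curves with constant $j$-invariant are not treated, and the numerical constants have not been optimized.

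\section*{2. Line bundles and differentials on the Weierstrass model.}

In this section $p\geq5$, $k=\overline{\F}_p$, $K=k(t)$, and $a,b\in W[t]$. We assume only that $\theta\not\equiv0\pmod p$. The identity
\begin{equation}\label{eq:ident}
a\Delta'-3a'\Delta=27b\theta
\end{equation}
shows that (\ref{eq:E}) reduces to an elliptic curve $\bar E/K$ with nonconstant $j$-invariant. Let $\bar N$ be its conductor degree. The reduced equation need not be minimal.

Let $f:\XX\to\PP^1_W$ be the projective Weierstrass model, with zero-section $O$. Write $X=\XX_k$ and $Y=\XX_\C$. Both surfaces have only isolated hypersurface singularities, so they are normal and their sheaves of K\"ahler $1$-forms are torsion-free. The singularities of $Y$ are rational double points. Every fiber of $f$ is integral, and $f_*\OO=\OO$, $R^1f_*\OO=\OO(-n)$, compatibly with base change.

For a sheaf on $X$, the twist $(D)$ means that we allow poles of order at most $D$ along the fiber $t=\infty$. Thus
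\begin{equation}\label{eq:van}
H^1(X,\OO(D))=0\qquad(0\leq D<n).
\end{equation}
We call a class or form \emph{odd} if the involution $y\mapsto-y$ negates it, and mark odd parts with a superscript minus sign.

\medskip
\textbf{2.1 Specializing the sections.}

\begin{lemma}\label{lem:pic}
The map $\Pic\XX\to\Pic X$ is injective with torsion-free cokernel, and both groups are finitely generated.
\end{lemma}

\begin{proof}
This is a standard argument (compare \cite{Raynaud}). On the formal completion of $\XX$, the map $h\mapsto\exp(ph)$ identifies $\OO$ with the kernel of $\OO^*\to\OO_X^*$. Now $H^1(\XX,\OO)=0$, and $H^2(\XX,\OO)=H^1(\PP^1_W,\OO(-n))$ is free over $W$. The first claim follows from Grothendieck's existence theorem. Since $H^1(X,\OO)=0$, the group $\Pic X$ equals the N\'eron--Severi group and is finitely generated.
\end{proof}

Let $\rho$ be the dimension over $\F_p$ of $(\Pic\XX/p\Pic\XX)^-$.

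\begin{proposition}\label{prop:spec}
We have $r\leq\rho+N-\bar N$.
\end{proposition}

\begin{proof}
The smooth locus $\GG$ of $f$ is a group scheme over $\PP^1_W$. Each of its sections is a Cartier divisor with normal bundle $\OO(-n)$. Let $\Gamma$ be the group of those $P\in\GG(\PP^1_\C)$ whose reduction $\bar P\in\bar E(K)$ lies in $\GG(\PP^1_k)$. (All points of $E(\C(t))$ are defined over a finite extension of $W[1/p]$, so they can be reduced.) The group $\Gamma$ has rank $r$. Indeed, $\GG(\PP^1_\C)$ has finite index in $E(\C(t))$. Moreover each $\bar P$ is defined over a finite field, and over a local field the points of nonsingular reduction form an open subgroup of a compact group.

For $P\in\Gamma$ let $c_P\in H^2(Y,\Q_\ell(1))^-$ be the class of $(P)-(-P)$, where $\ell\neq p$. Define $c_{\bar P}$ on $X$ in the same way. These classes are additive in $P$. Translating by $P$ gives
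\begin{equation}\label{eq:square}
c_P^2=-2n-2\,(2P)\cdot O,\qquad c_{\bar P}^2=-2n-2\,(2\bar P)\cdot O.
\end{equation}

The specialization map $\spe:H^2(X)^-\to H^2(Y)^-$ preserves the intersection form, because trace maps of flat morphisms commute with base change \cite[XVIII, 2.9]{SGA4}. By the Grothendieck--Ogg--Shafarevich formula, $H^2(Y)^-$ has dimension $N-4$. Let $V\subset\PP^1_k$ be the set over which $X$ has smooth fibers. By the same formula and Poincar\'e duality, the form on $H^1_c(V,R^1f_*\Q_\ell)$ has rank $\bar N-4$. This group maps isometrically to $H^2(X)^-$. Hence the image of $\spe$ has codimension at most $N-\bar N$.

The closure of a section $P$ has as its special fiber the cycle $\bar P$ plus a sum of fibers of $f$. Odd classes have degree zero on those fibers, so
\[
\spe\gamma\cdot c_P=\gamma\cdot c_{\bar P}\qquad(\gamma\in H^2(X)^-).
\]
Extend this by linearity to $P\in\Gamma\otimes\Q_\ell$. If $c_P=\spe\gamma$, then for every $Q\in\Gamma$
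\[
c_P\cdot c_Q=\gamma\cdot c_{\bar Q}=c_P\cdot\spe c_{\bar Q}=c_{\bar P}\cdot c_{\bar Q}.
\]
So the integer-valued bilinear form $c_P\cdot c_Q-c_{\bar P}\cdot c_{\bar Q}$ on $\Gamma$ has rank at most $N-\bar N$. Its radical $\Gamma_0$ has rank at least $r-(N-\bar N)$.

Let $P\in\Gamma_0$ be defined over the fraction field of a finite Galois extension $W'$ of $W$. By (\ref{eq:square}) we have $(2P)\cdot O=(2\bar P)\cdot O$, so the closure of $2P$ contains no fiber of $f$. This closure is then finite and birational over $\PP^1_{W'}$. It is therefore a section, and it lies in $\GG$ because its closed points do.

A Galois conjugate of this section has the same reduction, since $k$ is algebraically closed. The difference of the two thus has intersection number $-n$ with $O$, and so equals $O$. Hence $2P\in\GG(\PP^1_W)$, and $(2P)-(-2P)$ defines an odd line bundle on $\XX$. By (\ref{eq:square}), $c_P\neq0$ for nontorsion $P$. So the odd part of $\Pic\XX$ has rank at least that of $\Gamma_0$, and this rank is at most $\rho$.
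\end{proof}

\textbf{2.2 Odd differentials.}
Let $\Omega$ be the sheaf of K\"ahler $1$-forms of $X$ over $k$. Let $\Omega^2$ be the image of $\bigwedge^2\Omega$ in the rational $2$-forms. Let
\[
\Pol=(\Omega\otimes K)/\Omega
\]
be the sheaf of polar parts along the fibers, the tensor product being taken over $\OO_{\PP^1}$. Put
\[
\kappa_1=3y\,dx-2x\,dy,\qquad \kappa_2=x\kappa_1-\tfrac43a\,dy+y\,da,\qquad
J=\begin{pmatrix}2a&3b\\a'&b'\end{pmatrix},
\]
so that $\det J=\theta$. Everything in this subsection applies equally to $Y$, with $\C$ in place of $k$.

\begin{lemma}\label{lem:odd}
i) For $R=k[t]$ or $K$ we have $H^0(X_R,\Omega)^-=0$ and $H^1(X_R,\Omega)^-\cong R^2/JR^2$.\\
ii) $H^0(X_K,\Omega)=K\,dt$ and $H^0(X,\Omega)=0$.\\
iii) The odd sections of $\Pol$ over the affine $t$-line correspond bijectively to the vectors $s\in K^2/k[t]^2$ with $Js\in k[t]^2$. Away from $O$, the section corresponding to $s$ is represented by $s_1\kappa_1+s_2\kappa_2$.\\
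iv) For every $D$, the connecting map identifies $H^0(X,\Pol(D))^-$ with $H^1(X,\Omega(D))^-$. These spaces have dimension $10n-2$.
\end{lemma}

\begin{proof}
The scheme $U=X_R\setminus O$ is affine. So $H^0$ and $H^1$ are the kernel and cokernel of the map taking a form on $U$ to its polar part along $O$.

Write $g=x^3+ax+b$. The module $\Omega(U)^-$ is generated over $R[x]$ by $y\,dx$, $dy$ and $y\,dt$, and we have $g_x\,y\,dx=2g\,dy-g_t\,y\,dt$. Hence it is spanned over $R$ by $\kappa_1$, $\kappa_2$ and the forms $x^jdy$, $x^jy\,dt$ with $j\geq0$.

Along $O$ use the parameter $z=x/y$, for which $x=z^{-2}(1+O(z^4))$ and $y=z^{-3}(1+O(z^4))$. The odd polar parts have the basis $z^{-2j}dz$, $z^{1-2j}dt$ with $j\geq1$. The forms $x^jdy$ and $x^jy\,dt$ have leading terms $-3z^{-2j-4}dz$ and $z^{-2j-3}dt$. Their polar parts are therefore a basis of a complement to $Rz^{-2}dz\oplus Rz^{-1}dt$. The polar parts of $\kappa_1$ and $\kappa_2$ are
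\[
-(4a\,z^{-2}dz+a'z^{-1}dt)\qquad\text{and}\qquad-(6b\,z^{-2}dz+b'z^{-1}dt).
\]
Since $\theta\neq0$, this proves (i), and shows that our spanning set is a basis of $\Omega(U)^-$.

The relative differential $dx/y$ is odd, so the even forms on $X_K$ are the multiples of $dt$. Such a form is regular on $X$ only if it is regular on $\PP^1$, since $f$ is smooth at the generic point of every fiber. This gives (ii).

By (i) the odd cohomology of $X_K$ vanishes. So the connecting maps are isomorphisms on odd parts, both for $X$ and for its part over either standard affine chart. The fiber over $v\in\PP^1$ contributes the length of the cokernel of $J$ at $v$, which is the multiplicity of $\theta$ there. This gives (iv).

Finally suppose $Js\in k[t]^2$. Then the polar part of $s_1\kappa_1+s_2\kappa_2$ along $O$ has polynomial coefficients. Subtracting it near $O$ produces an odd section of $\Pol$, which vanishes only if $s\in k[t]^2$. Comparing dimensions gives (iii).
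\end{proof}

Let $T\subseteq H^0(X,\Pol)^-$ consist of the sections whose local representatives $\eta$ satisfy $d\eta\in\Omega^2$. We call
\[
w=\dim T
\]
the \emph{defect} of $X$. It is a sum of contributions from the zeros of $\theta$. To compute it, put $\omega=dt\wedge dx/y$ and
\[
\gamma_1=2ax+3b,\quad\gamma_2=3bx-\tfrac23a^2,\quad\gamma_3=a'x+b',\quad\gamma_4=b'x-\tfrac13aa'.
\]
These are the remainders of $3g$, $3xg$, $g_t$, $xg_t$ on division by $g_x$. Direct calculation gives $dt\wedge\kappa_i=\gamma_i\omega$, $d\kappa_1=\frac52\gamma_3\omega$ and $d\kappa_2=\frac72\gamma_4\omega$. Also $\Omega^2(U)^-$ is $\omega$ times the ideal $(g,g_x,g_t)$ of $k[t,x]$. So the part of $T$ over the affine line consists of the $s\in K^2/k[t]^2$ such that
\begin{equation}\label{eq:T}
Js\in k[t]^2,\qquad s_1'\gamma_1+s_2'\gamma_2+\tfrac52s_1\gamma_3+\tfrac72s_2\gamma_4\in\sum_{j=1}^4k[t]\,\gamma_j.
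\end{equation}
No further condition arises along $O$, where $X$ is smooth and regularity can be tested in codimension one.

\begin{lemma}\label{lem:defect}
i) Under the hypotheses of Theorem~\ref{thm:good}, $X$ has defect zero.\\
ii) The complex surface $Y$ always has defect zero.
\end{lemma}

\begin{proof}
i) Work locally at a zero $v$ of $\theta$. At a simple zero of $\Delta$ we have $a\Delta'\neq0$, so (\ref{eq:ident}) shows that $\Delta(v)\neq0$. In particular $a$ or $b$ is a unit at $v$. Let $s$ satisfy (\ref{eq:T}). After changing $s$ by a regular vector we may assume $2as_1+3bs_2=0$. Then $s=\sigma\cdot(3b,-2a)$ with $\sigma\theta$ regular, and the second expression in (\ref{eq:T}) is $\frac13\Delta\sigma'$ plus a regular multiple of $\sigma$. A pole of $\sigma$ would have order less than $p$, and would thus give this expression a pole. So $\sigma$ is regular.

ii) Take an element of $T$ supported on one fiber $\Phi$, and work analytically. Each germ of $Y$ is a quotient $(\C^2,0)/G$ by a finite linear group, and so is weighted homogeneous. The usual homotopy formula for the Euler vector field shows that every germ in $\Omega^2$ is the derivative of a germ in $\Omega$. We may therefore choose closed local representatives $\eta$.

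Their residue along the connected smooth locus of $\Phi$ is a well-defined constant. It is zero because the section is odd. A closed meromorphic $1$-form on $(\C^2,0)$ without residues is the differential of a meromorphic function \cite{CM}. Averaging over $G$, we get $\eta=dh$ locally, where $h$ has poles only along $\Phi$.

The polar parts of these functions glue to an odd section of $\OO(j\Phi)/\OO$ for some $j$. Since $H^0(\Phi,\OO)=\C$, every section of that sheaf comes from the base and is even. So $h$ is holomorphic and $\eta\in\Omega$.
\end{proof}

\textbf{2.3 The Manin map.}
Choose line bundles $L_1,\ldots,L_\rho$ on $\XX$ representing a basis of $(\Pic\XX/p\Pic\XX)^-$, with transition functions $g^i_{\alpha\beta}$ on a common open cover. To a vector $m\in k[t]^\rho$ with entries of degree at most $D$ we attach the cocycle
\[
m_{\alpha\beta}=\sum_im_i\dlog g^i_{\alpha\beta}
\]
on $X$, and its class $[m]\in H^1(X,\Omega(D))^-$. Write $m^{(e)}$ for the vector with entries $m_i^{p^e}$.

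\begin{lemma}\label{lem:manin}
There are polynomials $\mu_1,\ldots,\mu_\rho\in k[t]$ of degree less than $21n$ with the following properties. Let $p\mid D$, and let $m\in k[t^p]^\rho$ have degree at most $D$.\\
i) If $m_{\alpha\beta}=\eta_\beta-\eta_\alpha$ for closed local sections $\eta_\alpha$ of $\Omega(D)$, then $\sum m_i\mu_i=0$.\\
ii) The classes $[m]$ with $\sum m_i\mu_i=0$ span a space of dimension at most $w$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:odd}(i) there are local sections $\eta^i_\alpha$ of $\Omega\otimes K$ with $\dlog g^i_{\alpha\beta}=\eta^i_\beta-\eta^i_\alpha$. By Lemma~\ref{lem:odd}(ii) they are unique up to a common element of $K\,dt$. So the forms $d\eta^i_\alpha$ glue to a $2$-form on $X_K$ that does not depend on the choice. Write it as $\theta^{-2}\mu_i\,\omega$ with $\mu_i\in K$.

Over either affine chart, the corresponding dehomogenization of $\theta$ kills the odd part of $H^1$. On that chart we can thus choose the $\eta^i_\alpha$ with poles bounded by the divisor of $\theta$, and the poles of $d\eta^i_\alpha$ are bounded by twice that divisor. The divisor of $\omega$ is $n-2$ times the fiber at infinity. Hence $\mu_i$ is a polynomial of degree at most $(n-2)+2(10n-2)<21n$.

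Put $\eta^m_\alpha=\sum m_i\eta^i_\alpha$. Since $dm_i=0$, we have $d\eta^m_\alpha=\theta^{-2}(\sum m_i\mu_i)\,\omega$. In (i), the families $\eta_\alpha$ and $\eta^m_\alpha$ differ by an element of $K\,dt$. So $\eta^m_\alpha$ is closed, as required.

In (ii), the closed forms $\eta^m_\alpha$ define a section of $\Pol(D)$ whose image under the connecting map is $[m]$. The odd part of this section has the same image, and is also locally represented by closed forms. Multiplication by $t^{-D}$ on the part at infinity identifies $\Pol(D)$ with $\Pol$, and commutes with $d$ because $p\mid D$. Thus $[m]$ lies in the image of $T$.
\end{proof}

\textbf{2.4 Frobenius and linear relations.}
We now use that the $L_i$ are defined on $X_2=\XX\otimes W/p^2$.

\begin{proposition}\label{prop:frob}
Let $m\in k[t]^\rho$ have degree at most $D$, where $pD<n$. If $[m]=0$ in $H^1(X,\Omega(D))$, then $m^{(1)}_{\alpha\beta}=\eta'_\beta-\eta'_\alpha$ for closed local sections $\eta'_\alpha$ of $\Omega(pD)$.
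\end{proposition}

\begin{proof}
Near any smooth point of $X$, Frobenius lifts to an endomorphism $\phi$ of $X_2$ compatible with the Frobenius of $W$. For a unit $g$ at the generic point of $X_2$, define $u(g)\in k(X)$ by
\[
\phi(g)=g^p\,(1+p\,u(g)).
\]
Then $u$ is a homomorphism. As in \cite[\S2]{DI}, the map $\zeta=d\phi/p$ on rational $1$-forms is additive, satisfies $\zeta(h\eta)=h^p\zeta(\eta)$, and has
\[
\zeta(\dlog g)=\dlog g+du(g).
\]
Two lifts of Frobenius differ by $p$ times a derivation. Changing $\phi$ therefore changes $u(g)$ by $\lambda(\dlog g)$, where $\lambda$ is additive and $\lambda(h\eta)=h^p\lambda(\eta)$.

It follows that if $\sum h_j\dlog g_j=0$ on $X$, then $v=\sum h_j^p\,u(g_j)$ is independent of $\phi$, and
\begin{equation}\label{eq:dv}
dv=-\sum h_j^p\dlog g_j.
\end{equation}
Suppose that on some open set the $g_j$ are units and the $h_j$ are sections of $\OO(D)$. Choosing $\phi$ near each smooth point in turn, we see that $v$ is a section of $\OO(pD)$ on the smooth part of that set. As $X$ is normal, it is a section on the whole set.

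Now write $m_{\alpha\beta}=\eta_\beta-\eta_\alpha$ with $\eta_\alpha$ in $\Omega(D)$. After refining the cover we may write
\begin{equation}\label{eq:eta}
\eta_\alpha=\sum_jh_{\alpha j}\dlog g_{\alpha j},
\end{equation}
where the $g_{\alpha j}$ are local units on $X_2$ and the $h_{\alpha j}$ are sections of $\OO(D)$. Put
\[
v_{\alpha\beta}=\sum_im_i^p\,u(g^i_{\alpha\beta})-\sum_jh_{\beta j}^p\,u(g_{\beta j})+\sum_jh_{\alpha j}^p\,u(g_{\alpha j}).
\]
By the previous paragraph these are sections of $\OO(pD)$. They form a cocycle, because the $g^i_{\alpha\beta}$ are cocycles modulo $p^2$. By (\ref{eq:van}) we can write $v_{\alpha\beta}=v_\beta-v_\alpha$ with $v_\alpha$ in $\OO(pD)$. By (\ref{eq:dv}), the closed forms
\begin{equation}\label{eq:etap}
\eta'_\alpha=\sum_jh_{\alpha j}^p\dlog g_{\alpha j}-dv_\alpha
\end{equation}
have the required properties.
\end{proof}

\begin{proposition}\label{prop:indep}
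If $m\in k^\rho$ and $[m]=0$ in $H^1(X,\Omega)$, then $m=0$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:frob} with $D=0$, such vectors form a Frobenius-stable subspace of $k^\rho$. This subspace is spanned by vectors in $\F_p^\rho$. So it suffices to show that if $L\in\Pic\XX$ has transition functions satisfying $\dlog g_{\alpha\beta}=\eta_\beta-\eta_\alpha$ with $\eta_\alpha\in\Omega$, then $L$ is a $p$-th power. By Lemma~\ref{lem:pic} we need only prove this for $L|_X$.

Form $\eta'_\alpha$ as in (\ref{eq:eta}) and (\ref{eq:etap}). The differences $\eta_\alpha-\eta'_\alpha$ glue to an element of $H^0(X,\Omega)=0$. Hence $\eta_\alpha=\eta'_\alpha$ is closed and is fixed by the Cartier operator $\Car$. By Cartier's theorem \cite[\S9.2]{GS}, a form with these two properties over a field is a logarithmic derivative. So $\eta_\alpha=\dlog q_\alpha$ with $q_\alpha\in k(X)^*$, and we can arrange that $q_\beta=q_\alpha g_{\alpha\beta}$. Since $\eta_\alpha$ has no poles, the Cartier divisor defined by the $q_\alpha$ is $pZ$ for a Weil divisor $Z$. It remains to show that $Z$ is Cartier at the singular points. The following argument is a special case of a known description of logarithmic forms on singular schemes (see \cite{Morrow}).

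Write the completed local ring as $S/(\varphi)$, where $S$ is a power series ring in three variables. Lift the functions in (\ref{eq:etap}) to $S$. This gives a closed form $\tilde\eta$ lifting $\eta'_\alpha$, and $\Car\tilde\eta$ lifts $\eta_\alpha$ by (\ref{eq:eta}). Therefore
\[
\tilde\eta-\Car\tilde\eta=\varphi\,\xi+d(\varphi\psi)
\]
for some $1$-form $\xi$ and some $\psi\in S$. Let $\zeta$ be the $p$-linear map on $1$-forms over $S$ that sends $dz$ to $z^{p-1}dz$ for each variable $z$. Its values are closed, and $\Car\zeta$ is the identity. The convergent series
\[
\tilde\eta-d(\varphi\psi)+\sum_{i\geq1}\zeta^i(\varphi\,\xi)
\]
is thus closed and fixed by $\Car$, and it still lifts $\eta_\alpha$. By Cartier's theorem and unique factorization in $S$, it equals $\dlog\varepsilon$ for a unit $\varepsilon$.

Then $q_\alpha/\varepsilon$ has derivative zero in the fraction field of the normal ring $S/(\varphi)$, and so is a $p$-th power there. Hence $Z$ is principal in the completion. By faithful flatness it is principal in the local ring.
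\end{proof}

\section*{3. The rank bounds.}

We first combine the results of Section~2 at a fixed prime.

\begin{proposition}\label{prop:main}
Let $p\geq5$, $n\geq2$, $a,b\in W[t]$ and $\theta\not\equiv0\pmod p$. Let $l$ be the largest integer with $p^l<n$. Then
\[
r\leq(N-\bar N)+44\,w+(10n-2)\,(42/43)^l.
\]
\end{proposition}

\begin{proof}
Let $m$ range over the vectors in $k[t]^\rho$ of degree at most $D$. Let $A_e(D)$ be the dimension of the space of classes $[m^{(e)}]\in H^1(X,\Omega(p^eD))$. Let $M_e(D)$ be the dimension of the space of polynomials $\sum m_i^{p^e}\mu_i$. As $k$ is perfect, each of these dimensions is the codimension of the corresponding space of relations. We have
\begin{align}
M_{e+1}(D)&\leq A_e(D)&&(e\geq0,\ p^{e+1}D<n),\label{eq:1}\\
A_e(D)&\leq M_e(D)+w&&(e\geq1),\label{eq:2}\\
A_e(0)&=\rho,\qquad A_e(D)\leq10n-2&&(e\geq0).\label{eq:3}
\end{align}
Here (\ref{eq:1}) follows from Proposition~\ref{prop:frob} and Lemma~\ref{lem:manin}(i), (\ref{eq:2}) from Lemma~\ref{lem:manin}(ii), and (\ref{eq:3}) from Proposition~\ref{prop:indep} and Lemma~\ref{lem:odd}(iv).

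Put $D_e=\lfloor(n-1)/p^e\rfloor$, so that $D_l\geq1$ and $D_{l+1}=0$. We claim that
\begin{equation}\label{eq:growth}
M_e(D_e)\geq\tfrac{43}{42}\,M_e(D_{e+1})\qquad(1\leq e\leq l).
\end{equation}
Set $\tau=t^{p^e}$, and identify $k[t]$ with $k[\tau]^{p^e}$ using the basis $1,t,\ldots,t^{p^e-1}$. Then $M_e(D)$ is the dimension of the span $V_D$ of the $\tau^j\mu_i$ with $0\leq j\leq D$. Let $\nu$ be the rank of the $\mu_i$ over $k(\tau)$.

Multiplication by $\tau$ maps $V_D/V_{D-1}$ onto $V_{D+1}/V_D$, so the dimensions of these quotients are nonincreasing. Since $\dim V_D\geq\nu(D+1)$ for all $D$, each quotient has dimension at least $\nu$. Thus
\[
M_e(D_e)\geq M_e(D_{e+1})+\nu\,(D_e-D_{e+1}).
\]
On the other hand $\deg\mu_i<21n\leq21(D_e+1)p^e$, so the coordinates of $\mu_i$ have degree less than $21(D_e+1)$ in $\tau$. Projection to a suitable set of $\nu$ coordinates is injective on every $V_D$. Hence
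\[
M_e(D_{e+1})\leq\nu\,\bigl(21(D_e+1)+D_{e+1}\bigr)\leq42\,\nu\,(D_e-D_{e+1}).
\]
The last step amounts to $21(D_e-1)\geq43D_{e+1}$, which holds because $D_e\geq\max(1,5D_{e+1})$. This proves (\ref{eq:growth}).

Write $M_e$ for $M_e(D_e)$. By (\ref{eq:growth}), (\ref{eq:2}) and (\ref{eq:1}) we have $M_e\geq\frac{43}{42}(M_{e+1}-w)$, that is,
\[
M_e-43w\geq\tfrac{43}{42}\,(M_{e+1}-43w)\qquad(1\leq e\leq l).
\]
Also $M_{l+1}\geq\rho-w$ and $M_1\leq A_0(D_1)\leq10n-2$. Therefore $\rho-44w\leq(10n-2)(42/43)^l$, and Proposition~\ref{prop:spec} completes the proof.
\end{proof}

Since $p^{l+1}\geq n$ and $\log(43/42)>1/43$, we have
\begin{equation}\label{eq:power}
(10n-2)\,(42/43)^l\leq11\,n^{1-1/(43\log p)}.
\end{equation}
Under the hypotheses of Theorem~\ref{thm:good} we have $N=\bar N=12n$, and $w=0$ by Lemma~\ref{lem:defect}(i). This proves Theorem~\ref{thm:good}.

\medskip
We turn to Theorem~\ref{thm:global}. Let $F$ be the number field, of degree $d_F$, and put $\Lambda=\log(3nB\delta)$. All implied constants are absolute. An unramified prime $\pp$ of $F$ above $p$ gives an embedding $\OO_F\to W$. The numbers $n$, $N$, $r$ do not depend on the embedding, since all points of $E(\C(t))$ are defined over $\overline{\Q}(t)$. We shall bound $N-\bar N$ and $w$ on average over $\pp$, by expressing them through ranks of matrices.

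Call a matrix over $\OO_F$ \emph{small} if it has $O(n)$ rows and columns and all conjugates of its entries are at most $e^{O(\Lambda)}$. Let $e_\pp$ be the amount by which its rank drops modulo $\pp$. A nonzero minor of maximal size is divisible by $\pp^{e_\pp}$ for every $\pp$. So Hadamard's inequality gives, for a small matrix,
\begin{equation}\label{eq:had}
\sum_\pp e_\pp\log\mathrm{N}\pp=O(d_F\,n\Lambda).
\end{equation}
Call $\pp$ \emph{admissible} if it is unramified, does not divide $6$, and divides neither the highest nor the lowest nonzero coefficient of $a$, $\Delta$ or $\theta$.

\begin{lemma}\label{lem:matrices}
There are five small matrices such that, at every admissible prime, $N-\bar N+44w$ is at most $2$ plus $44$ times the sum of their rank drops.
\end{lemma}

\begin{proof}
We begin with $w$. On the affine line write $s=\sigma/\theta$ in (\ref{eq:T}), where $\sigma$ is a pair of polynomials of degree less than $\deg\theta$. The conditions become
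\[
J\sigma=\theta\,q,\qquad
6\theta^2\bigl(s_1'\gamma_1+s_2'\gamma_2+\tfrac52s_1\gamma_3+\tfrac72s_2\gamma_4\bigr)=6\theta^2\sum_{j=1}^4h_j\gamma_j
\]
for a pair of polynomials $q$ and polynomials $h_1,\ldots,h_4$. We may require $q$ and the $h_j$ to have degree at most $28n$. Indeed, the determinant of $\gamma_1,\gamma_2$ in the basis $x,1$ is $-\Delta/3$, so we can reduce $h_3,h_4$ modulo $\Delta$ and then solve for $h_1,h_2$.

This is a linear system in $(\sigma,q,h)$ with a small matrix. It is valid both in characteristic zero and modulo an admissible prime. The contribution of the affine line to $w$ is the nullity of this system minus the nullity of its restriction to $\sigma=0$. In characteristic zero the two nullities agree, by Lemma~\ref{lem:defect}(ii). The second can only increase on reduction. So the contribution is at most the rank drop. A second matrix does the same for the chart at infinity.

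For the conductor, let $z(f_1,f_2,\ldots)$ denote the degree of the gcd of polynomials $f_i$ of degree at most $12n$. It is the codimension of the image of the map $(h_i)\mapsto\sum h_if_i$, where $\deg h_i<24n-\deg f_i$, in the polynomials of degree less than $24n$. This remains true modulo $\pp$ when the degree of $f_1$ is preserved. Consider
\begin{multline*}
\bigl(\deg\Delta-z(\Delta,\Delta')\bigr)+\bigl(z(a,b)-z(a,b,a',b')\bigr)\\
-2\,z(a,a',a'',a''',b,b',\ldots,b^{(5)}).
\end{multline*}
In characteristic zero the first bracket counts the singular fibers over the affine line, the second counts the additive ones, and the last term vanishes by minimality. The expression is then at least $N-2$.

Modulo $\pp$, each zero of $\Delta$ contributes at most $1$ to the first bracket, and each common zero of $a$ and $b$ contributes at most $1$ to the second. Each point where the equation is not minimal contributes $-2$ or less to the last term. So the expression is at most $\bar N$. Since $\deg\Delta$ is preserved and $z(a,b)$ cannot decrease, the remaining three gcds supply the other three matrices.
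\end{proof}

Let $Q=c_3\Lambda\exp(\sqrt{\log n})$, with $c_3$ a large absolute constant. Give each prime $\pp$ the weight $e(\pp/p)\log\mathrm{N}\pp$, where $e(\pp/p)$ is its ramification index. The primes above the rational primes $5\leq p\leq Q$ have total weight $d_F\sum\log p\geq d_FQ/2$. The ramified ones have total weight at most $2d_F\log\delta$, because $\pp^{e(\pp/p)-1}$ divides the different. The other inadmissible ones have total weight $O(d_F\Lambda)$. So admissible primes with $p\leq Q$ have total weight at least $d_FQ/4$.

By (\ref{eq:had}) and Lemma~\ref{lem:matrices}, one of them satisfies
\[
N-\bar N+44w\leq2+O(n\Lambda/Q)=O\bigl(n\exp(-\sqrt{\log n})\bigr).
\]
At this prime, Proposition~\ref{prop:main} and (\ref{eq:power}) give
\[
r=O\Bigl(n\exp(-\sqrt{\log n})+n\exp\Bigl(-\frac{\log n}{43\log Q}\Bigr)\Bigr).
\]
Finally $\log Q=O\bigl(\sqrt{\log n}+\log\log(3B\delta)\bigr)$, and Theorem~\ref{thm:global} follows. \qed

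\end{document}
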